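\documentclass[aps,twocolumn,floatfix]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ri}{{\rm i}}

\begin{document}

\title{Heat Conduction in a Hard-Particle Gas on a Ring: A Lower Bound with Exponent 1/3}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a lower bound on the Green-Kubo heat conductivity of $N$ hard-point particles with alternating masses, on a ring and at zero total momentum. For every mass ratio, the running integral of the heat current autocorrelation reaches at least ${\rm const}\times N^{1/3}(\ln N)^{-1/6}$ before the time $N^{4/3}$. The exponent $\alpha\approx 0.33$, which Grassberger, Nadler and Yang extracted from simulations of this system, thus becomes a rigorous lower bound for the maximum of the integral. We also show that an integral with a smaller exponent $\alpha$ at the sound traversal time cannot saturate there: it goes on to $N^{(1-\alpha)/2}$, up to a logarithm. The dynamics is deterministic, and nothing is assumed about ergodicity, local equilibrium or the decay of correlations. We prove no upper bound, and the steady state between heat baths is not covered.
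\end{abstract}

\maketitle

A one-dimensional fluid damps its long sound waves very slowly. Since these waves carry heat, the conductivity of a momentum conserving system of $N$ particles is believed to grow like $\kappa\sim N^\alpha$, instead of approaching the constant required by Fourier's law \cite{llp03,d08}. Renormalization arguments \cite{nr02} and nonlinear fluctuating hydrodynamics \cite{vb12,s14,ms15} give $\alpha=1/3$ for generic systems, the value associated with the Kardar-Parisi-Zhang (KPZ) equation. Both rest on a hydrodynamic description which has not been derived from Newton's laws.

The simplest test case is the gas of hard points with alternating masses. After conflicting reports of divergent \cite{h99,d01} and finite \cite{ghn01} conductivity, Grassberger, Nadler and Yang (GNY) \cite{gny02} simulated it in two ways. With heat baths at the ends they obtained $\alpha=0.32^{+0.03}_{-0.01}$. On a ring with zero total momentum they saw the heat current autocorrelation decay like $t^{-0.66}$ up to times of order $N$, so that the Green-Kubo integral gives $\alpha=0.34$. Such extrapolations are delicate. For nearly equal masses the data look normal over a wide range of sizes \cite{cwcb14}. On a ring the sound waves return and distort the correlations \cite{czwz14}. And if the integral on a ring is extended to infinite time, simulations and hydrodynamics indicate $N^{1/2}$ rather than $N^{1/3}$ \cite{bdg10,dsr18}.

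Published proofs of divergence concern mainly chains with added conservative noise \cite{bbo06,bg14}. For Hamiltonian systems, Prosen and Campbell \cite{pc00} applied Mazur's inequality \cite{m69} to the total momentum, but this detects only convection and gives nothing when the momentum is fixed to zero. The work closest to ours replaces the momentum by expressions quadratic in conserved densities \cite{p14,mdy20,d22}; quadratic test functions also underlie the superdiffusive bounds for lattice gases in \cite{lqsy04}. Combined with a light cone, such quantities give a positive but finite lower bound on transport coefficients. Doyon \cite{d22} also obtains the KPZ exponent as a bound, under the unproven assumption that three-point functions cluster on the superdiffusive scale.

We borrow from these papers the idea of testing the current against the intensity of a sound wave. The lifetime of that wave, however, will not be assumed. We bound it in terms of the Green-Kubo integral itself, and this closes the argument for the very ring studied by GNY.

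Let $N$ be even, with $m_i=1$ for even $i$ and $m_i=r>0$ for odd $i$. We put $\bar m=(1+r)/2$ and $M=N\bar m$. On a ring of length $L$ the positions satisfy $x_{i+N}=x_i+L$, and a state is given by the gaps $y_i=x_{i+1}-x_i$ and the velocities $v_i$, $0\le i<N$. Particles move freely and collide elastically. This is a billiard in a polyhedron. Apart from a null set of initial states there are only binary collisions, finitely many in any finite time, and the flow preserves Lebesgue measure \cite{cfs82}.

We choose units with temperature $T=1$. In the ensemble $\nu$ the gaps are uniformly distributed subject to $L=N$, and the total momentum is $P=0$. The velocities may be either canonical, or microcanonical with energy $N/2$. With $J=\frac12\sum_i m_iv_i^3$, the running Green-Kubo integral is
\be
 \kappa_N(t)=\frac1N\int_0^t\langle J(s)J(0)\rangle_\nu\,ds .
\ee
It can oscillate because of the returning sound waves. We therefore average it in time (the Einstein-Helfand form) and take the largest value reached so far,
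\be
 K(t)=\sup_{0<s\le t}\ \frac1s\int_0^s\kappa_N(s')\,ds' .
\ee
Any lower bound on $K(t)$ is also one on $\max_{s\le t}\kappa_N(s)$. By stationarity,
\be
 \Big\langle\Big(\int_0^s J\,dt\Big)^2\Big\rangle_\nu
 =2N\int_0^s\kappa_N\,dt\le 2NsK(s).                 \label{helfand}
\ee

A rough argument shows what to expect. The longest right-moving sound wave has an energy of order 1. It adds about $1/N$ to $\langle J(t)J(0)\rangle/N$ for as long as it lives, and hence adds to $\kappa_N$ the number of round trips it survives. In this gas the momentum flux is exactly twice the energy density, so only the heat current can damp the wave. If $K(N)\le B$, its amplitude should change by about $\sqrt{B/N}$ per round trip. Even if all these changes add coherently, it survives $\sqrt{N/B}$ round trips. Thus $\kappa_N$ can stay below $B$ only if $B\gtrsim N^{1/3}$. The precise statement is the following.

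\medskip
{\bf Theorem.} {\it For every $r>0$ there are $a>0$ and $N_0$ such that, for all even $N\ge N_0$ and for both versions of $\nu$,
\be
 K(N^{4/3})\ \ge\ a\,\frac{N^{1/3}}{(\ln N)^{1/6}} .      \label{main}
\ee
More generally, if $K(N)\le B$ for some $B$ with $\sqrt{\ln N}\le B\le N/(\ln N)^4$, then
\be
 K(t)\ge a\,\frac tN\quad\text{for}\quad
 1\le t\le\frac{N^{3/2}}{B^{1/2}(\ln N)^{1/4}} .          \label{late}
\ee}

Equation (\ref{main}) follows from Eq.(\ref{late}) with $B=N^{1/3}(\ln N)^{-1/6}$, where we may take $a\le1$. Indeed, either $K(N)>B$ already, or Eq.(\ref{late}) applies at $t=NB\le N^{4/3}$. It remains to prove Eq.(\ref{late}). From now on we assume $K(N)\le B$, take $N$ large, and write $\Lambda=\sqrt{\ln N}$. The letter $C$ denotes constants depending only on $r$. We first pass to a product ensemble and establish a light cone. We then carry the bound on the total current over to the smallest non-zero wave number, deduce that the sound wave is long-lived, and compute its overlap with the current.

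Let $\mu$ be the ensemble in which all variables are independent, the $y_i$ being exponential with mean 1 and the $v_i$ Gaussian with variance $1/m_i$. It is stationary, because its density depends only on $L$ and on the energy. Brackets $\langle\cdot\rangle$ and $L^2$ norms $\|\cdot\|$ without subscript refer to $\mu$. Let $w=P/M$, and let
\[
 \tilde E=\tfrac12\sum_i m_i(v_i-w)^2,\qquad
 \tilde J=\tfrac12\sum_i m_i(v_i-w)^3
\]
be the energy and the current in the center of mass frame. Put $\lambda=L/N$. Put $\theta=1$ in the canonical case and $\theta=(2\tilde E/N)^{1/2}$ in the microcanonical one. The rescaled state $(y_i/\lambda,(v_i-w)/\theta)$ has distribution $\nu$ and is independent of $(\lambda,\theta,w)$. If $J_0(t)$ is the current along its trajectory, Galilean and scale invariance give $\tilde J(t)=\theta^3J_0(\theta t/\lambda)$.

Let $\chi$ be the indicator of the event $|\lambda-1|\le\frac13$, $|\theta-1|\le\frac13$, $|w|\le1$. It is conserved, and $\langle1-\chi\rangle\le Ce^{-N/C}$. On this event $\theta s/\lambda\le2s$. Applying Eq.(\ref{helfand}) to the two halves of the rescaled time interval, we get for all $s>0$
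\be
 \Big\|\chi\int_0^s\tilde J\,dt\Big\|\le C\sqrt{NsK(s)} .   \label{Jt}
\ee
With the sound velocity $c=\sqrt{3/\bar m}$ we define local heat currents
\be
 j_i=\tfrac12m_i(v_i^3-c^2v_i).
\ee
At equal times they are independent and have zero mean. Their sum is
\be
 \sum_i j_i=\tilde J+Z,\qquad
 Z=3w\big(\tilde E-\tfrac N2\big)+\tfrac12Mw^3 .            \label{Z}
\ee
Here $w$ is Gaussian with variance $1/M$ and independent of $\tilde E$, so $\|Z\|\le C$. Also $\|(1-\chi)\tilde J\|\le C$. Since $s\le\sqrt{Ns}$ for $s\le N$, it follows that
\be
 \Big\|\int_0^s\sum_i j_i\,dt\Big\|\le C\sqrt{NBs},\qquad s\le N .  \label{total}
\ee

We now group the particles into $n=N/2$ cells and write
\[
 A_l(s)=\int_0^s(j_{2l}+j_{2l+1})\,dt,\quad
 G_s(l)=\langle A_l(s)A_0(s)\rangle ,
\]
with $l$ taken modulo $n$ and $|l|\le n/2$. Translation invariance makes $G_s$ even. We claim that for $V=V_0\Lambda$, with a sufficiently large constant $V_0$,
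\be
 |G_s(l)|\le CN^{-3}\quad\text{if}\quad
 \Lambda\le s\le N,\ \ |l|\ge Vs .                          \label{cone}
\ee

To see this, let $\rho=\lceil Vs\rceil-1\ge Vs/2$. Let the block ${\cal B}_l$ consist of the initial velocities of particles $2l-\rho,\dots,2l+1+\rho$ and of the gaps between them. Take two copies of the system, each with distribution $\mu$, which share ${\cal B}_0$ and are otherwise independent. Unroll both onto the line, with $x_0(0)=0$. Let $\varphi(t)$ be the integral from 0 to $t$ of the largest speed present in either copy, and consider the shrinking interval
\[
 x_{-\rho}(0)+\varphi(t)<x<x_{\rho+1}(0)-\varphi(t).
\]
No particle can enter it, and a collision inside it involves only particles inside it. By induction over the finitely many collision times, the two copies agree in this interval. Particles 0 and 1 remain there up to time $s$, provided that the $\rho$ initial gaps on either side of this pair add up to more than $2\varphi(s)$.

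Each of the two sums exceeds $\rho/2\ge Vs/4$, except with probability at most $e^{-\rho/8}$, and $\rho\ge\frac12V_0\ln N$. With $m_*=\min(1,r)$, Jensen's inequality and stationarity of each copy give
\[
 \big\langle e^{m_*\varphi(s)^2/4s^2}\big\rangle
 \le2\sum_i\big\langle e^{m_*v_i^2/4}\big\rangle\le3N .
\]
Hence $\varphi(s)\le Vs/8$, except with probability at most $3Ne^{-m_*V^2/256}$. For large $V_0$ the two copies thus have the same $A_0(s)$, except with probability $N^{-20}$. As $\langle A_0^4\rangle^{1/4}\le Cs\le CN$, H\"older's inequality shows that their values of $A_0$ differ by at most $CN^{-4}$ in norm. So $A_0$ is within $CN^{-4}$ of its conditional mean given ${\cal B}_0$, and the same holds for $A_l$ and ${\cal B}_l$. For $|l|\ge Vs$ the two blocks are disjoint, and the conditional means are independent and centered. This proves Eq.(\ref{cone}).

The next step goes from wave number zero to the smallest non-zero one, $q_1=2\pi/n$. For multiples $q$ of $q_1$ in $(-\pi,\pi]$ let
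\be
 S_s(q)=\sum_lG_s(l)\cos ql
 =\frac1n\Big\|\sum_le^{-\ri ql}A_l(s)\Big\|^2 .
\ee
Independence of the $j_i$ gives $S_s(q)\le Cs^2$, and Eq.(\ref{total}) gives $S_s(0)\le CBs$ for $s\le N$. Let $0<\eta\le1$ be a constant to be fixed below, and set
\[
 s_*=\frac{\eta}{q_1V},\qquad
 b=\sup\Big\{\frac{S_s(q)}s:\ 0<s\le s_*,\ |q|Vs\le\eta\Big\}.
\]
The number $b$ is finite, and we shall bound it in terms of itself. For arbitrary $q'$ and $s\le s_*$, cut $[0,s]$ into $p=\max(1,\lceil|q'|Vs/\eta\rceil)$ equal pieces. The triangle inequality yields
\be
 S_s(q')\le p^2S_{s/p}(q')\le bs\,\big(1+|q'|Vs/\eta\big).    \label{growth}
\ee

Now take a pair $(s,q)$ from the definition of $b$. If $s\le\Lambda$, then $S_s(q)/s\le C\Lambda\le CB$. Otherwise put $R=Vs$, so that $1\le R\le n/2\pi$ and $|q|R\le\eta$. Fix a smooth even function $h$ with values in $[0,1]$, equal to 1 on $[-1,1]$ and to 0 outside $[-2,2]$, and let
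\[
 \psi(l)=(\cos ql-1)\,h(l/R),\qquad
 \hat\psi(q')=\sum_l\psi(l)e^{\ri q'l}.
\]
By Eq.(\ref{cone}) and Parseval's identity,
\be
 S_s(q)-S_s(0)=\frac1n\sum_{q'}\hat\psi(q')S_s(q')+O(N^{-2}).  \label{parseval}
\ee
As a function of $l/R$, $\psi$ and its first three derivatives are bounded by a constant times $\eta^2$. Three summations by parts therefore give
\[
 |\hat\psi(q')|\le C\eta^2R\,(1+R|q'|)^{-3}.
\]
Together with Eq.(\ref{growth}), this bounds the first term on the right of Eq.(\ref{parseval}) by
\[
 C\eta\,bs\;\frac Rn\sum_{q'}(1+R|q'|)^{-2}\le C_1\eta\,bs ,
\]
where $C_1\ge1$ depends only on $h$. (This is a local form of Bernstein's inequality for trigonometric polynomials. One power of $\eta$ survives because $S_s$ is even in $q$.) Taking the supremum, we find $b\le CB+C_1\eta b$. The choice $\eta=1/(2C_1)$ gives $b\le CB$. In particular,
\be
 S_s(q_1)\le CBs\quad\text{for}\quad
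 s\le s_*={\rm const}\times N/\Lambda .                      \label{transfer}
\ee

We turn to the sound wave. Let $k=2\pi/L$ and $\bar x=\sum_im_ix_i/M$. The phases $\zeta_i=e^{-\ri k(x_i-\bar x)}$ depend only on the gaps. The amplitude of the longest right-moving wave is
\be
 U=\frac1{2\sqrt N}\sum_im_i(v_i^2+cv_i)\,\zeta_i .
\ee
Colliding particles have the same phase, so conservation of energy and momentum makes $U$ continuous in time. Between collisions $\dot\zeta_i=-\ri k(v_i-w)\zeta_i$. Using $v(v^2+cv)=c(v^2+cv)+v^3-c^2v$, we obtain the exact equation
\be
 \dot U=-\ri\Omega U-\frac{\ri k}{\sqrt N}\,I,\qquad
 I=\sum_ij_i\zeta_i ,                                        \label{sound}
\ee
with the conserved frequency $\Omega=k(c-w)$.

To relate $I$ to Eq.(\ref{transfer}), notice that $(x_i-x_{i'})/L$ is, up to sign, a beta variable. It has mean $(i-i')/N$ and variance at most $1/(4N)$. Averaging over $i'$ with weights $m_{i'}/M$ shows that there is a non-random angle $\phi$ with
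\be
 \big\|\zeta_i-e^{\ri\phi}e^{-\ri q_1\lfloor i/2\rfloor}\big\|\le CN^{-1/2}
                                                             \label{phase}
\ee
for all $i$. Since $\sum_le^{-\ri q_1l}=0$, both $\|\sum_i\zeta_i\|$ and $\|\sum_im_i\zeta_i\|$ are at most $C\sqrt N$. Consequently $\|U\|\le C$. The $j_i$ are centered and independent of each other and of the gaps. Thus $\|I\|\le C\sqrt N$, and replacing the $\zeta_i$ in $I$ by the non-random phases of Eq.(\ref{phase}) costs at most $C$ in norm, at any time. For ${\cal I}(s)=\int_0^sI\,dt$ and $s\le s_*$ we get
\be
 \|{\cal I}(s)\|\le\sqrt{nS_s(q_1)}+Cs\le C\sqrt{NBs}.        \label{Ibound}
\ee

Our test function is $F=g(U)=\sqrt{1+|U|^2}$. It satisfies $\|F\|\le C$, and it changes by no more than $|U|$ does. Solving Eq.(\ref{sound}) and integrating by parts, we have
\[
 |F(s)-F(0)|\le\frac k{\sqrt N}
 \Big(|{\cal I}(s)|+|\Omega|\int_0^s|{\cal I}(t)|\,dt\Big).
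\]
Where $\chi=1$, both $k$ and $|\Omega|$ are at most $C/N$. By Eq.(\ref{Ibound}), the quantity $\epsilon(s)=\|\chi\,(F(s)-F(0))\|$ is then at most $C\sqrt{Bs}/N$ for $s\le s_*$. Longer intervals are cut into $\lceil s/s_*\rceil$ equal pieces, whose contributions we simply add. Altogether,
\be
 \epsilon(s)\le C\,\frac{\sqrt{Bs}}N+C\,\frac{s\sqrt{B\Lambda}}{N^{3/2}}
 \qquad\text{for all }s>0 .                                   \label{life}
\ee

That this slow quantity carries heat is a purely static fact. We show that there is a constant $a_0>0$ with
\be
 \langle\chi\tilde JF\rangle\ge a_0                           \label{overlap}
\ee
for all large $N$. By Eq.(\ref{Z}), $\tilde J=Q+\frac32D-Z$, where
\[
 Q=\frac12\sum_i(m_iv_i^3-3v_i),\qquad
 D=\sum_i\Big(1-\frac{m_i}{\bar m}\Big)v_i .
\]
The first term is a sum of third Hermite polynomials, and Gaussian integration by parts gives
\[
 \langle QF\rangle=\sum_i\frac1{2m_i^2}\,\langle\partial_i^3F\rangle,
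 \qquad\partial_i=\partial/\partial v_i .
\]
We regard $g$ as a function on $\mathbb R^2$. Its first three derivatives are bounded, and the smaller eigenvalue of its Hessian $g''$ is $F^{-3}$. Moreover $\partial_iU=N^{-1/2}m_i(v_i+c/2)\zeta_i$, $\partial_i^2U=N^{-1/2}m_i\zeta_i$ and $\partial_i^3U=0$. The chain rule leads to
\[
 \langle QF\rangle=\frac3{2N}\sum_i
 \Big\langle\Big(v_i+\frac c2\Big)g''[\zeta_i,\zeta_i]\Big\rangle+O(N^{-1/2}).
\]
One more integration by parts shows that $\langle v_i\,g''[\zeta_i,\zeta_i]\rangle=O(N^{-1/2})$. Jensen's inequality gives $\langle F^{-3}\rangle\ge\|F\|^{-3}$, and so
\be
 \langle QF\rangle\ge\tfrac34\,c\,\|F\|^{-3}-CN^{-1/2}.        \label{QF}
\ee
Inserting $\chi$ changes this by an exponentially small amount.

The term $D$ is a time derivative. The partial sums $\beta_i=\sum_{0\le i'\le i}(m_{i'}/\bar m-1)$ are periodic, and $Y=\sum_i\beta_i(y_i-1)$ satisfies $\dot Y=D$ and $\|Y\|\le C\sqrt N$. Equation (\ref{sound}) gives $|\dot F|\le k|I|/\sqrt N$, hence $\|\chi\dot F\|\le C/N$. By stationarity,
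\[
 |\langle\chi DF\rangle|=|\langle\chi Y\dot F\rangle|\le CN^{-1/2}.
\]
For the term $Z$, let $U_0$ and $F_0$ be $U$ and $F$ with each $v_i$ replaced by $v_i-w$. Then
\[
 U-U_0=\frac w{\sqrt N}\sum_im_i\Big(v_i+\frac{c-w}2\Big)\zeta_i .
\]
The second and fourth moments of $w$ are $O(N^{-1})$ and $O(N^{-2})$. For fixed gaps $\sum_im_iv_i\zeta_i$ is Gaussian with variance $M$, while $\sum_im_i\zeta_i$ is independent of $w$ and has norm at most $C\sqrt N$. Thus $\|F-F_0\|\le\|U-U_0\|\le CN^{-1/2}$. The map $v_i\to v_i-2w$ preserves $\mu$, $\chi$ and $F_0$, and it reverses the sign of $Z$. Therefore $\langle\chi ZF_0\rangle=0$ and $|\langle\chi ZF\rangle|\le CN^{-1/2}$. With Eq.(\ref{QF}) this proves Eq.(\ref{overlap}).

If $F$ were exactly conserved, Mazur's inequality would now finish the proof. As it is not, we treat the time scales one by one. Let $\bar J_s=\chi s^{-1}\int_0^s\tilde J\,dt$. Since $\bar J_{2s}$ is the mean of $\bar J_s$ and its translate by the time $s$, stationarity gives
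\[
 \langle(\bar J_s-\bar J_{2s})F\rangle
 =\tfrac12\big\langle\bar J_s\,\big(F(0)-F(-s)\big)\big\rangle
 \le\tfrac12\|\bar J_s\|\,\epsilon(s).
\]
We sum this over $s=t/2,t/4,\dots$. As $\bar J_s\to\chi\tilde J$ in norm for $s\to0$, Eq.(\ref{overlap}) yields
\be
 a_0\le\|\bar J_t\|\,\|F\|+\frac12\sum_s\|\bar J_s\|\,\epsilon(s).   \label{dyadic}
\ee
Let $t$ be in the range of Eq.(\ref{late}), i.e. $1\le t\le N^{3/2}/\sqrt{B\Lambda}$, and put $\delta=NK(t)/t$. By Eq.(\ref{Jt}), $\|\bar J_s\|\le C\sqrt{\delta t/s}$ for all $s\le t$. We use this for $s\ge1$, which comprises at most $C\ln N$ terms, and we use $\|\bar J_s\|\le\|\tilde J\|\le C\sqrt N$ for $s<1$. With Eq.(\ref{life}), we arrive at
\[
 a_0\le C\sqrt\delta\,\Big(1+\frac{\sqrt{Bt}\,\ln N}N
 +\frac{t\sqrt{B\Lambda}}{N^{3/2}}\Big)+C\sqrt{\frac BN}\,.
\]
The third term in the bracket is at most 1 by the choice of $t$. The second is at most $(B/N)^{1/4}\ln N\le1$. Finally, $\sqrt{B/N}\le(\ln N)^{-2}$ tends to zero. Hence $\delta$ is bounded below by a positive constant. This is Eq.(\ref{late}), and the theorem is proven.

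The result bears directly on the analysis of GNY. Their picture of a power law with a cut-off at $t\propto N$ corresponds to $|\langle J(t)J(0)\rangle_\nu|/N\le t^{-\gamma}f(t/N)$, with $\int_0^\infty\xi^{-\gamma}f(\xi)\,d\xi<\infty$. This implies $K(t)\le CN^{1-\gamma}$ at all times, and Eq.(\ref{main}) then forces $\gamma\le2/3$. Their value $0.66$ is thus essentially the largest which that picture permits. Conversely, suppose that $K(N)\le N^\alpha$ with $0<\alpha<1/3$. By Eq.(\ref{late}) the integral later reaches $aN^{(1-\alpha)/2}(\ln N)^{-1/4}$, which is much larger than $N^\alpha$, so that there is no cut-off at $t\propto N$. In particular, the Green-Kubo integral on a ring cannot stay bounded for any fixed mass ratio, however close to 1.

Alternation of the masses entered only through the size of the cells and the periodicity of the $\beta_i$. With larger cells the same proof applies to any periodic pattern of masses. The logarithm in Eq.(\ref{main}) is due to the fastest particles, which widen the light cone by the factor $\Lambda$.

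We should also say where the theorem falls short of the full picture of GNY. It bounds the maximum over cut-off times on a finite ring. It does not determine the limit of $\kappa_N(t)$ for $t\to\infty$, it does not establish the $t^{-2/3}$ tail of the infinite system, and it says nothing about the stationary current between heat baths. Nor is it expected to be sharp for the late-time integral, in view of \cite{bdg10,dsr18}. The loss occurs in the second term of Eq.(\ref{life}), where successive changes of the sound amplitude were allowed to add coherently. If the first term alone held up to $s=N^{3/2}$, with $B=K(N^{3/2})$, then Eq.(\ref{dyadic}) would give the predicted $N^{1/2}$ up to a logarithm. We have not proven this.

To summarize, we have shown from the equations of motion alone that the Green-Kubo integral of the alternating-mass hard-point gas on a ring grows to at least $N^{1/3}$, up to a factor $(\ln N)^{1/6}$, for every mass ratio. The reason is that the heat current both damps the longest sound wave and is carried by it. A small conductivity would let this wave circulate for so long that the conductivity could not be small.

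\end{document}
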